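# Spectral Variation of Normal Matrices in Unitarily Invariant Norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mirsky asked whether the eigenvalues of two normal matrices can be matched with an error controlled, in every unitarily invariant norm, by the difference of the matrices. Bounds independent of the dimension are classical for the Frobenius norm and the operator norm. We construct a single matching whose $k$th largest displacement is, for every $k$, at most an absolute constant times the mean of the $k$ largest singular values of the difference. This is optimal up to the constant, already for Hermitian matrices. It gives dimension-free bounds in all Schatten norms with $p>1$ and in all $Q$-norms, and a factor $O(\log n)$ in every unitarily invariant norm. For the trace norm we reduce this factor to $O(\sqrt{\log n})$, but do not remove it. The results hold for joint eigenvalues of commuting tuples as well.

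## 1 Introduction

Let $A$ and $B$ be $n\times n$ matrices with eigenvalues $a_1,\dots,a_n$ and $b_1,\dots,b_n$, and let $|||\cdot|||$ be a unitarily invariant norm. A basic task of perturbation theory is to establish inequalities of the form
$$
\min_\pi\,|||\operatorname{Diag}(a_i-b_{\pi(i)})|||\le C\,|||A-B|||, \tag{1.1}
$$
where $\pi$ ranges over the permutations. For Hermitian matrices, Lidskiĭ's theorem gives (1.1) with $C=1$. In 1960, Mirsky [17] raised the same question for normal matrices.

The constant $1$ is correct for the Frobenius norm, by the theorem of Hoffman and Wielandt [10]. It is wrong for the Schatten norms with $p<2$, as $2\times2$ examples show, and also for the operator norm [11]. The remaining problem is whether $C$ can be chosen independently of $n$. Bhatia, Davis, and McIntosh [5] proved that it can for the operator norm. For general norms, positive results concern special pairs, such as two unitary matrices or two normal matrices with a normal difference; see [1, 2]. To our knowledge, no dimension-free bound for arbitrary normal matrices has been obtained in any Schatten norm with $p\notin\{2,\infty\}$. Comparison with the two known cases costs a power of $n$, for instance $n^{1/4}$ when $p=4$ and $n^{1/2}$ when $p=1$.

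We settle this problem for all $p>1$. More precisely, we find a permutation for which the distances $|a_i-b_{\pi(i)}|$, sorted as $\delta_1\ge\dots\ge\delta_n$, satisfy
$$
\delta_k\le\frac Ck\sum_{j=1}^k s_j(A-B)\qquad(1\le k\le n). \tag{1.2}
$$
Here $s_j$ is the $j$th largest singular value and $C$ is absolute. At $p=1$ we fall short of a dimension-free bound: we prove (1.1) with a constant of order $\sqrt{\log n}$.

Our argument resembles the proof by Bùi, Bùi, and Clason of Lidskiĭ's theorem in spectral decomposition systems [7, Section 5]; for symmetric matrices, that approach goes back to Lewis [15]. That proof has three steps.

1. Use duality to reduce the assertion to a family of scalar inequalities.
2. Express the quantity to be estimated as the increment of a spectral function along a segment.
3. Control this increment by the formula for (sub)gradients of spectral functions and a trace inequality.

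Normal matrices lie outside the framework of [7], because the segment between two of them need not consist of normal matrices. Our proof has three analogous steps, with a different path. Our dual inequalities are the cut conditions of a flow network. To each cut we attach a path of *Hermitian* matrices of order $2n$, built from the distance functions to the two sides of the cut. The parameter of the path is the resolution at which the spectra are observed.

Two ingredients are borrowed. The combination of Fourier averaging with a marriage theorem comes from [5]. Our Hermitian matrices are modeled on the spectral localizer of Loring and Schulz-Baldes [16], to which we add a monotone penalty term.

Section 2 fixes the setting and collects two elementary tools. Section 3 proves the cut inequalities (Proposition 3.3). Section 4 derives (1.2) (Theorem 4.1), shows that it is optimal, and draws consequences for norms and for compact operators. Section 5 treats the trace norm (Theorem 5.2).

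## 2 Commuting tuples

For a matrix $X$, we write $\|X\|$ for the operator norm, $\|X\|_p$ for the Schatten norms, and $\|X\|_{(k)}=\sum_{j\le k}s_j(X)$ for the Ky Fan norms. These norms do not increase under pinching, that is, under deletion of the off-diagonal blocks of a block matrix [1, Chapter IV]. On $\mathbb R^m$, the Euclidean norm is $|\cdot|$ and the maximum norm is $|\cdot|_\infty$.

### 2.1 Definitions and assumptions

**Assumption 2.1.** Each of $(A_l)_{1\le l\le m}$ and $(B_l)_{1\le l\le m}$ is a tuple of commuting Hermitian $n\times n$ matrices. They have orthonormal joint eigenbases $(e_i)$ and $(e_j')$, with joint eigenvalues $a_i\in\mathbb R^m$ and $b_j\in\mathbb R^m$. We put
$$
U=[e_i^*e_j'],\qquad X_l=[(a_i-b_j)_l\,U_{ij}],\qquad 
\mu_k=\frac1k\sum_{l=1}^m\|A_l-B_l\|_{(k)}.
$$

The matrix $U$ is unitary, and $X_l=[e_i^*(A_l-B_l)e'_j]$ has the singular values of $A_l-B_l$. For a permutation $\pi$, we denote by $\delta_k(\pi)$ the $k$th largest of the numbers $|a_i-b_{\pi(i)}|$. All constants below depend on $m$ only.

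It is convenient to treat both spectra together. Let $I=I_+\sqcup I_-$ consist of two copies of $\{1,\dots,n\}$. Give $p\in I$ the *position* $x_p=a_p$ if $p\in I_+$, and $x_p=b_p$ if $p\in I_-$. On $\mathbb C^I$, define
$$
H=\begin{pmatrix}0&U\\U^*&0\end{pmatrix},\qquad 
\Gamma=\begin{pmatrix}\mathrm{Id}&0\\0&-\mathrm{Id}\end{pmatrix}.
$$
Then $H^2=\mathrm{Id}$, and each of $\pm1$ is an eigenvalue of $H$ of multiplicity $n$.

We identify a function $g\colon\mathbb R^m\to\mathbb R$ with the diagonal matrix $\operatorname{Diag}(g(x_p))$. The $l$th coordinate function gives a matrix $D_l$, and the indicator of a set $Q$ gives a projection $P_Q$. For $r>0$, let $\mathcal Q_r$ be the partition of $\mathbb R^m$ into the cubes $r\nu+[0,r)^m$, $\nu\in\mathbb Z^m$.

**Definition 2.2.** A matrix $T$ on $\mathbb C^I$ has *width $r$* if $T_{pq}=0$ whenever $|x_p-x_q|_\infty>r$.

### 2.2 Examples

**Example 2.3 (normal matrices).** Write normal matrices as $A=A_1+\mathrm iA_2$ and $B=B_1+\mathrm iB_2$ with Hermitian parts. Assumption 2.1 holds with $m=2$, and the joint eigenvalues are the eigenvalues in $\mathbb C=\mathbb R^2$. By the triangle inequality,
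$$
\mu_k\le\frac2k\|A-B\|_{(k)}. \tag{2.1}
$$

**Example 2.4 (commuting normal matrices).** Commuting normal matrices have a common orthonormal eigenbasis. Hence two $d$-tuples of commuting normal matrices satisfy Assumption 2.1 with $m=2d$. The Frobenius norm case of (1.1) in this setting is due to Bhatia and Bhattacharyya [3].

### 2.3 Basic estimates

Fix $\varepsilon=1/24$ and a $C^1$ function $h\colon\mathbb R\to[0,1]$ such that $h=0$ on $(-\infty,-\varepsilon]$, $h=1$ on $[\varepsilon,\infty)$, and $0\le h'\le1/\varepsilon$. The spectral function
$$
\Phi(L)=\sum_i h(\lambda_i(L))
$$
is a smoothed count of the positive eigenvalues of a Hermitian matrix $L$. By the gradient formula for spectral functions ([14]; see also [7, Section 4.2]), $\Phi$ is continuously differentiable and $\nabla\Phi(L)=h'(L)$.

**Lemma 2.5.** *Let $L$ and $R$ be Hermitian, with $R\preceq c\,\mathrm{Id}$ for some $c\ge0$. Let $\mathcal E$ be the spectral subspace of $L$ for $[-\varepsilon,\varepsilon]$. If $v^*Rv\le0$ on a subspace of $\mathcal E$ of codimension at most $\kappa$, then*
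$$
\operatorname{tr}(\nabla\Phi(L)R)\le c\kappa/\varepsilon .
$$

*Proof.* Let $P$ be the orthogonal projection onto $\mathcal E$. Since $h'(L)=Ph'(L)P$, the trace inequality for Hermitian matrices gives
$$
\operatorname{tr}(h'(L)R)=\operatorname{tr}(h'(L)PRP)\le\sum_i\lambda_i(h'(L))\,\lambda_i(PRP),
$$
with eigenvalues in decreasing order. The eigenvalues of $h'(L)$ lie in $[0,1/\varepsilon]$. By the min-max principle, $PRP$ has at most $\kappa$ positive eigenvalues, and none exceeds $c$. ∎

**Lemma 2.6.** *Let $T$ have width $r$.*

(i) *If $g\colon\mathbb R^m\to\mathbb R$ is $\ell$-Lipschitz for $|\cdot|_\infty$, then $\|[g,T]\|\le2\cdot3^m r\ell\,\|T\|$.*

(ii) *If $T\succeq0$, then $T\preceq3^m\sum_{Q\in\mathcal Q_r}P_QTP_Q$.*

*Proof.* We have $T=\sum_{\nu\in\{-1,0,1\}^m}T^\nu$, where $T^\nu=\sum_{Q\in\mathcal Q_r} P_{Q+r\nu}TP_Q$.

(i): The set $Q\cup(Q+r\nu)$ lies in a cube of side $2r$, on which $g$ differs from a constant by at most $r\ell$. Thus $\|[g,P_{Q+r\nu}TP_Q]\|\le2r\ell\|T\|$. For fixed $\nu$, these blocks occupy disjoint sets of rows and disjoint sets of columns. Hence the same bound holds for $[g,T^\nu]$, and we sum over $\nu$.

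(ii): Let $v\in\mathbb C^I$ and $v_Q=P_Qv$. Positivity gives $2|v_{Q'}^*Tv_Q|\le v_{Q'}^*Tv_{Q'}+v_Q^*Tv_Q$. Sum this over the pairs $(Q,Q')=(Q,Q+r\nu)$. ∎

## 3 Local geometry of the two spectra

Let $S\subset I_+$ and $T\subset I_-$. Every perfect matching contains at least $|S|+|T|-n$ pairs that join $S$ to $T$. Our aim is to assign an integer $\kappa_Q$ to each dyadic cube so that this number is controlled by the cubes lying near both $S$ and $T$. Large cubes should carry little total weight.

We begin by removing the entries of $H$ that join distant positions. Take a real even function $\eta_0\in C_c^\infty((-\frac12,\frac12)^m)$ with $\int\eta_0^2=1$, and let $\eta=\eta_0*\eta_0$. Then $\eta$ is supported in $(-1,1)^m$ and
$$
\eta(y)=\int e^{\mathrm i\xi\cdot y}\rho(\xi)\,d\xi
$$
for a probability density $\rho$ in the Schwartz class. Write $\alpha_\xi(Y)=e^{\mathrm i\xi\cdot D}Ye^{-\mathrm i\xi\cdot D}$, where $\xi\cdot D=\sum_l\xi_lD_l$. For $t>0$, set
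$$
H_t=\int\alpha_{\xi/t}(H)\rho(\xi)\,d\xi=\Big[\eta\Big(\frac{x_p-x_q}{t}\Big)H_{pq}\Big]. \tag{3.1}
$$

**Lemma 3.1.** *The matrix $H_t$ is a Hermitian contraction of width $t$ that anticommutes with $\Gamma$, and $H_t\to H$ as $t\to\infty$. There is a constant $c_1$ such that $\|t\,\partial_tH_t\|\le c_1$.*

*Proof.* The first sentence follows from (3.1). Next, $y\cdot\nabla\eta(y)=\int e^{\mathrm i\xi\cdot y}\rho_1(\xi)\,d\xi$ for a Schwartz function $\rho_1$. Hence $-t\,\partial_tH_t=\int\alpha_{\xi/t}(H)\rho_1(\xi)\,d\xi$, and we take $c_1=\int|\rho_1|$. ∎

Unlike $H$, the matrix $H_t$ can be singular. We now show that it is bounded below once a few directions, each confined to one cube, have been excluded.

**Proposition 3.2.** *Under Assumption 2.1, there are subspaces $\mathcal F_Q\subset\operatorname{range}P_Q$, indexed by the dyadic cubes, with the following properties. Here $r\in2^{\mathbb Z}$, $\kappa_Q=\dim\mathcal F_Q$, and $c_2$ is a constant.*

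(i) *If $t\in[r/4,r/2]$ and $z\perp\mathcal F_Q$ for all $Q\in\mathcal Q_r$, then $\|z\|\le\sqrt2\,\|H_tz\|$.*

(ii) *If $1\le k\le n$ and $r>c_2\mu_k$, then $\sum_{Q\in\mathcal Q_r}\kappa_Q\le c_2k\mu_k/r$.*

*Proof.* The function $\omega(\xi)=\max_{1/4\le u\le1/2}u^m\rho(u\xi)$ decays faster than any power. Put
$$
G=\int\big(H-\alpha_{\xi/r}(H)\big)^2\omega(\xi)\,d\xi\succeq0,\qquad\tau=3^{-m}/2 .
$$
For $Q\in\mathcal Q_r$, let $\mathcal F_Q$ be the spectral subspace of $P_QGP_Q$ for $(\tau,\infty)$.

(i): Both $H$ and $\alpha_\xi(H)$ have square $\mathrm{Id}$. Therefore
$$
\begin{aligned}
0\preceq\mathrm{Id}-H_t^2&\preceq\mathrm{Id}-H_t^2+(H-H_t)^2
=2\,\mathrm{Id}-HH_t-H_tH\\
&=\int\big(H-\alpha_{\xi/t}(H)\big)^2\rho(\xi)\,d\xi\preceq G .
\end{aligned}
$$
The last step is the substitution $\xi\mapsto(t/r)\xi$. Since $\mathrm{Id}-H_t^2$ has width $r$, Lemma 2.6(ii) yields
$$
\|z\|^2-\|H_tz\|^2\le3^m\sum_{Q\in\mathcal Q_r}z^*P_QGP_Qz\le3^m\tau\|z\|^2=\tfrac12\|z\|^2 .
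$$

(ii): The two nonzero blocks of $[D_l,H]$ are $X_l$ and $-X_l^*$, so $\sum_l\|[D_l,H]\|_{(k)}\le2k\mu_k$. Integrating the derivative of $u\mapsto\alpha_{u\xi/r}(H)$ over $[0,1]$, we obtain
$$
\|H-\alpha_{\xi/r}(H)\|_{(k)}\le2k\mu_k|\xi|_\infty/r .
$$
Also $\|H-\alpha_{\xi/r}(H)\|\le2$. With $c_2=4\tau^{-1}\int|\xi|_\infty\,\omega(\xi)\,d\xi$, it follows that $\|G\|_{(k)}\le\tau c_2k\mu_k/r$.

The pinching $\sum_QP_QGP_Q$ has exactly $N=\sum_Q\kappa_Q$ eigenvalues above $\tau$. Hence
$$
\min\{N,k\}\le\|G\|_{(k)}/\tau\le c_2k\mu_k/r<k .
$$
The minimum therefore equals $N$, which proves (ii). ∎

The next result is the core of the paper. For $S\subset I$, write $x(S)=\{x_p:p\in S\}$.

**Proposition 3.3.** *There are a constant $\Lambda$ and an integer $c_3\ge1$ with the following property. Under Assumption 2.1, for a dyadic cube $Q$ of side $r$, let $Q^*$ be the set of points at $|\cdot|_\infty$-distance at most $\Lambda r$ from $Q$. If $S\subset I_+$ and $T\subset I_-$ satisfy $x(S)\cap x(T)=\varnothing$, then*
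$$
|S|+|T|-n\le c_3\sum_{Q\in\mathcal C(S,T)}\kappa_Q, \tag{3.2}
$$
*where $\mathcal C(S,T)$ is the set of dyadic cubes $Q$ for which $Q^*$ meets both $x(S)$ and $x(T)$.*

*Proof.* We may assume that $S$ and $T$ are nonempty. Set
$$
c=c_1+1,\qquad K=\frac{4\cdot3^m}{\varepsilon^2},\qquad M=\frac{4c}{\varepsilon},\qquad\Lambda=\frac{(M+2)K}2,\qquad c_3=\Big\lceil\frac c\varepsilon\Big\rceil .
$$

*Step 1: the path.* Let $d_S$ and $d_T$ be the $|\cdot|_\infty$-distance functions to $x(S)$ and $x(T)$, and let $d=\min\{d_S,d_T\}$. For $t>0$, define
$$
\varphi_t=\max\Big\{-1,\min\Big\{1,\frac{d_T-d_S}{Kt}\Big\}\Big\},\qquad
\psi_t=\varepsilon\Big(\frac d{Kt}-M\Big)_+,
$$
and consider the Hermitian matrices
$$
L_t=H_t+\Gamma\varphi_t-\psi_t .
$$
As $t\to\infty$, we have $L_t\to H$.

For small $t$, we have $\varphi_t=1$ on $x(S)$ and $\varphi_t=-1$ on $x(T)$, while $\psi_t$ vanishes on both sets. Moreover, $H_t$ then has no nonzero entry with both indices in $S\cup T$. The compression of $L_t$ to $\mathbb C^{S\cup T}$ is thus the identity, so at least $|S|+|T|$ eigenvalues of $L_t$ are $\ge1$. Consequently,
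$$
\lim_{t\to\infty}\Phi(L_t)=n,\qquad\Phi(L_t)\ge|S|+|T|\quad\text{for small }t. \tag{3.3}
$$

*Step 2: its velocity.* Let a dot denote $-t\,\partial_t$, and let $\Pi_t$ be the coordinate projection onto the indices $p$ with $\psi_t(x_p)>0$. The path is continuous, and it is smooth except at finitely many values of $t$. Away from these values, $\|\dot H_t\|\le c_1$, $\|\dot\varphi_t\|\le1$, and $\dot\psi_t\succeq\varepsilon M\,\Pi_t$. Hence
$$
\dot L_t\preceq c\,(\mathrm{Id}-4\Pi_t). \tag{3.4}
$$

*Step 3: vectors near the kernel.* Fix $r\in2^{\mathbb Z}$ and a nonexceptional $t\in[r/4,r/2]$. Introduce the $[0,1]$-valued cutoffs
$$
\chi=(1-\psi_t/\varepsilon)_+,\qquad\theta=1-|\varphi_t| .
$$
Each of $\varphi_t$, $\chi$, and $\theta$ is $2/(Kt)$-Lipschitz. By Lemma 2.6(i), its commutator with $H_t$ has norm at most $\varepsilon^2$.

Let $v$ be a unit vector in the spectral subspace of $L_t$ for $[-\varepsilon,\varepsilon]$, and suppose that
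$$
\theta\chi v\perp\mathcal F_Q\qquad\text{for all }Q\in\mathcal Q_r . \tag{3.5}
$$
We claim that $v^*\dot L_tv\le0$. Put $y=\chi v$. Since $0\le\psi_t\chi\le\varepsilon$, the vector
$$
(H_t+\Gamma\varphi_t)y=\chi L_tv+[H_t,\chi]v+\psi_t\chi v
$$
has norm at most $3\varepsilon$. Because $H_t$ anticommutes with $\Gamma$,
$$
(H_t+\Gamma\varphi_t)^2=H_t^2+\varphi_t^2+\Gamma[\varphi_t,H_t].
$$
It follows that $\|H_ty\|^2+\|\varphi_ty\|^2\le10\varepsilon^2$, so both norms are at most $4\varepsilon$. By (3.5) and Proposition 3.2(i),
$$
\|\theta y\|\le\sqrt2\,\|H_t\theta y\|\le\sqrt2\,(4\varepsilon+\varepsilon^2)\le8\varepsilon .
$$
Thus $\|y\|\le\|\theta y\|+\|\varphi_ty\|\le12\varepsilon=\frac12$. The function $1-\chi$ takes values in $[0,1]$ and vanishes where $\psi_t=0$. Therefore
$$
\|\Pi_tv\|\ge\|(1-\chi)v\|=\|v-y\|\ge\tfrac12 .
$$
The claim now follows from (3.4).

*Step 4: integration.* At any point where $\theta\chi\ne0$, we have $d<(M+1)Kt$ and $|d_T-d_S|<Kt$, whence $\max\{d_S,d_T\}<\Lambda r$. So the condition in (3.5) is automatic for $Q\notin\mathcal C(S,T)$. In other words, (3.5) imposes at most
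$$
\kappa(r)=\sum_{Q\in\mathcal Q_r\cap\,\mathcal C(S,T)}\kappa_Q
$$
linear conditions on $v$. Lemma 2.5, applied with $R=\dot L_t$, gives
$$
-t\,\partial_t\Phi(L_t)\le c_3\kappa(r).
$$
Integrating against $dt/t$ and using $\log 2<1$, we get $\Phi(L_{r/4})-\Phi(L_{r/2})\le c_3\kappa(r)$. Summation over $r\in2^{\mathbb Z}$ and (3.3) yield (3.2). ∎

## 4 Matching the eigenvalues

### 4.1 The optimal bound for each displacement

We now read the numbers $c_3\kappa_Q$ as capacities. Recall that a finite network with integer capacities has an integer maximum flow, whose value is the least capacity of a cut [9].

**Theorem 4.1.** *Under Assumption 2.1, there is a permutation $\pi$ such that*
$$
\delta_k(\pi)\le C_m\,\mu_k\qquad(1\le k\le n),
$$
*where $C_m$ depends only on $m$. In particular, any two normal matrices satisfy (1.2) with $C=2C_2$.*

*Proof.* Let $\mathcal H$ be the set of dyadic cubes $Q$ such that $\kappa_Q>0$ and $Q^*$ contains two distinct points of $x(I)$. Every such cube meets $x(I)$. Its side is bounded below because $Q^*$ contains two distinct positions, and bounded above by Proposition 3.2(ii). Hence $\mathcal H$ is finite.

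Form a network whose nodes are a source, a sink, the elements of $I$, and two nodes $Q^{\rm in}$ and $Q^{\rm out}$ for each $Q\in\mathcal H$. Its arcs are the following:

- from the source to each $i\in I_+$, and from each $j\in I_-$ to the sink, with capacity $1$;
- from $i\in I_+$ to $j\in I_-$ when $a_i=b_j$, with capacity $n$;
- from $i\in I_+$ to $Q^{\rm in}$ when $a_i\in Q^*$, and from $Q^{\rm out}$ to $j\in I_-$ when $b_j\in Q^*$, with capacity $n$;
- from $Q^{\rm in}$ to $Q^{\rm out}$, with capacity $c_3\kappa_Q$.

We show that every cut has capacity at least $n$. It suffices to consider a cut that severs no arc of the second or third kind. Let $S$ be the part of $I_+$ on the source side and $T$ the part of $I_-$ on the sink side. Then $x(S)\cap x(T)=\varnothing$. If $Q\in\mathcal C(S,T)$ and $\kappa_Q>0$, then $Q\in\mathcal H$, the node $Q^{\rm in}$ is on the source side, and $Q^{\rm out}$ is on the sink side. By Proposition 3.3, the capacity of the cut is at least
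$$
(n-|S|)+(n-|T|)+c_3\sum_{Q\in\mathcal C(S,T)}\kappa_Q\ge n .
$$

There is therefore an integer flow of value $n$. It decomposes into $n$ paths, which define a permutation $\pi$. A pair matched directly has distance $0$. A pair matched through a cube of side $r$ has distance at most $\sqrt m\,(1+2\Lambda)r$.

Fix $k$ and a number $R>2c_2c_3\mu_k$. By Proposition 3.2(ii), the number of pairs matched through cubes of side at least $R$ does not exceed
$$
\sum_{r\in2^{\mathbb Z},\ r\ge R}\frac{c_2c_3k\mu_k}r\le\frac{2c_2c_3k\mu_k}R<k .
$$
Hence $\delta_k(\pi)\le\sqrt m\,(1+2\Lambda)R$. Letting $R$ decrease to $2c_2c_3\mu_k$ proves the first assertion. The second follows from (2.1). ∎

No better bound on $\delta_k$ in terms of the singular values of $A-B$ is possible, apart from the constant.

**Proposition 4.2.** *Let $s_1\ge\dots\ge s_n\ge0$, $1\le k\le n$, and $\gamma>0$. There are Hermitian matrices $A$ and $B$ such that $A-B$ has singular values $s_1,\dots,s_n$ and, for every permutation $\pi$,*
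$$
\delta_k(\pi)\ge\frac1k\sum_{j\le k}s_j-\gamma .
$$

*Proof.* Let $F$ be the unitary Fourier matrix of order $k$, and set
$$
V=F\operatorname{Diag}(s_1,\dots,s_k)F^*\oplus\operatorname{Diag}(s_{k+1},\dots,s_n).
$$
The first $k$ diagonal entries of $V$ equal $\bar s=k^{-1}\sum_{j\le k}s_j$. Take $B=R\operatorname{Diag}(1,\dots,n)$ and $A=B+V$. By first-order perturbation of simple eigenvalues, $A$ has eigenvalues $jR+V_{jj}+o(1)$ as $R\to\infty$. For $j\le k$ and large $R$, such an eigenvalue is at distance at least $\bar s-\gamma$ from the whole spectrum of $B$. ∎

### 4.2 Unitarily invariant norms

A unitarily invariant norm is a *$Q$-norm* if $|||X|||^2=|||X^*X|||'$ for another unitarily invariant norm $|||\cdot|||'$.

**Corollary 4.3.** *Let $A$ and $B$ be normal $n\times n$ matrices. Take $\pi$ and $C$ from Theorem 4.1, and put $\Delta=\operatorname{Diag}(a_i-b_{\pi(i)})$.*

(i) *For $1<p<\infty$, $\ \|\Delta\|_p\le C\,\dfrac p{p-1}\,\|A-B\|_p$.*

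(ii) *For every $Q$-norm, $\ |||\Delta|||\le2C\,|||A-B|||$.*

(iii) *For every unitarily invariant norm, $\ |||\Delta|||\le C(1+\log n)\,|||A-B|||$.*

*Proof.* By (1.2) and Hardy's inequality, for every $q\le n$,
$$
\sum_{k\le q}\delta_k(\pi)^p\le\Big(\frac{Cp}{p-1}\Big)^p\sum_{k\le q}s_k(A-B)^p .
$$
Taking $q=n$ gives (i). Taking $p=2$ gives $\|\Delta^*\Delta\|_{(q)}\le4C^2\|(A-B)^*(A-B)\|_{(q)}$ for all $q$. Inequalities valid for all Ky Fan norms extend to all unitarily invariant norms [1, Theorem IV.2.2], so (ii) follows. In the same way, (iii) follows from
$$
\|\Delta\|_{(q)}\le C\,\|A-B\|_{(q)}\sum_{k\le q}\frac1k .\qquad∎
$$

**Remark 4.4.** These results relate to earlier work as follows.

(i) The case $k=1$ of (1.2) is the theorem of [5], and the case $p=2$ of Corollary 4.3(i) is the theorem of [10], in both cases up to the constant. Our constant is much larger than the values $2.91$ from [4] and $1$ from [10]. On the other hand, one permutation serves for all the norms simultaneously.

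(ii) For real Lipschitz functions $f$ and $1<p<\infty$, it is known that $\|f(A)-f(B)\|_p\le c_p\operatorname{Lip}(f)\|A-B\|_p$ [13], and there is a weak-type version at $p=1$ [8]. Together with Lidskiĭ's theorem, these estimates match the real numbers $f(a_i)$ with the numbers $f(b_j)$. That matching depends on $f$, whereas (1.1) requires a matching of the points themselves.

(iii) Corollary 4.3(i) has no dimension-free analogue for $p<1$. This follows from Proposition 4.2 with $k=n$ and $(s_j)=(1,0,\dots,0)$.

### 4.3 Compact normal operators

An *extended enumeration* of the eigenvalues of a compact normal operator is a sequence that lists the nonzero eigenvalues with multiplicity and may contain any number of zeros.

**Corollary 4.5.** *Let $A$ and $B$ be compact normal operators on a Hilbert space. Their eigenvalues have extended enumerations $(a_i)$ and $(b_i)$ such that, for every $k\ge1$, fewer than $k$ indices satisfy $|a_i-b_i|>C\|A-B\|_{(k)}/k$. In particular,*
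$$
\Big(\sum_i|a_i-b_i|^p\Big)^{1/p}\le C\,\frac p{p-1}\,\|A-B\|_p\qquad(1<p<\infty).
$$

*Proof.* Obtain $A^N$ and $B^N$ by replacing the eigenvalues of modulus at most $1/N$ by zero. The sum of their ranges is finite-dimensional and reduces both operators. Theorem 4.1 provides a matching on this space, and
$$
\tfrac1k\|A^N-B^N\|_{(k)}\le\tfrac1k\|A-B\|_{(k)}+\tfrac2N .
$$

Label the nonzero eigenvalues of $A$ and $B$ with multiplicity. By a diagonal argument, there is a subsequence along which the partner of each label either is eventually one fixed label, or eventually differs from every fixed label. In the first case we pair the two labels. In the second case the value of the partner tends to zero, and we pair the label with a zero.

Any $k$ distinct pairs so obtained are limits of $k$ distinct pairs of the finite matchings. This proves the first assertion, and Hardy's inequality gives the second. ∎

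For the self-adjoint case see [12], and for $p=2$ see [6].

## 5 The trace norm

Hardy's inequality fails at $p=1$, because about $\log n$ scales may contribute equally. We now show that the contribution of a scale is bounded by the square root of the trace norm lost in smoothing at that scale. These losses have a bounded sum.

We first record a stability property of the triangle inequality.

**Lemma 5.1.** *Let $Y$ and $Z$ be square matrices of operator norm at most $b$, and let $e=\|Y\|_1+\|Z\|_1-\|Y+Z\|_1$. Then*
$$
|\operatorname{Im}\operatorname{tr}(Y^*Z)|\le b\sqrt{2e\,(\|Y\|_1+\|Z\|_1)} .
$$

*Proof.* After multiplying both matrices on the left by one unitary matrix, we may assume that $Y+Z\succeq0$. Then $e=e_Y+e_Z$, where $e_Y=\|Y\|_1-\operatorname{Re}\operatorname{tr}Y$ and $e_Z$ is defined likewise. Write $Y=W|Y|$ with $W$ unitary. We have $2e_Y=\|(W-\mathrm{Id})|Y|^{1/2}\|_2^2$, and hence
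$$
\big\|Y-|Y|\big\|_2^2\le2b\,e_Y,\qquad\|Y\|_2^2\le b\|Y\|_1 .
$$
The same estimates hold for $Z$. The number $\operatorname{tr}(|Y||Z|)$ is real, and
$$
\operatorname{tr}(Y^*Z)-\operatorname{tr}(|Y||Z|)=\operatorname{tr}\big((Y-|Y|)^*Z\big)+\operatorname{tr}\big(|Y|(Z-|Z|)\big).
$$
The right-hand side has modulus at most $b\sqrt{2e_Y\|Z\|_1}+b\sqrt{2e_Z\|Y\|_1}$. The Cauchy–Schwarz inequality completes the argument. ∎

As before, we pass to dual inequalities, which are now indexed by Lipschitz functions. We adjoin the value of the function as an additional coordinate. This resembles the product construction in [7, Section 4.1]; its use together with Fourier multipliers comes from the work on operator Lipschitz estimates in [8].

**Theorem 5.2.** *Under Assumption 2.1,*
$$
\min_\pi\sum_i|a_i-b_{\pi(i)}|\le C_m'\sqrt{\log(2n)}\,\sum_{l=1}^m\|A_l-B_l\|_1 ,
$$
*where $C'_m$ depends only on $m$. In particular, normal matrices satisfy (1.1) in the trace norm with constant $2C_2'\sqrt{\log(2n)}$.*

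*Proof.* By scaling, we may assume that $\sum_l\|X_l\|_1=1$. By Birkhoff's theorem and Kantorovich–Rubinstein duality, the left-hand side is the supremum of $\sum_if(a_i)-\sum_jf(b_j)$ over the functions $f\colon\mathbb R^m\to\mathbb R$ that are $1$-Lipschitz for $|\cdot|$. Fix such an $f$, and put
$$
y_{ij}=a_i-b_j,\qquad w_{ij}=f(a_i)-f(b_j),\qquad z_{ij}=(y_{ij},w_{ij})\in\mathbb R^{m+1}.
$$
Then $|w_{ij}|\le|y_{ij}|$. Since the rows and columns of $U$ are unit vectors, the quantity to be estimated equals $\sum_{i,j}w_{ij}|U_{ij}|^2$.

*Step 1: separation of scales.* Let $\zeta_0$ be a smooth, radial, radially nonincreasing function on $\mathbb R^m$ that equals $1$ for $|y|\le1$ and $0$ for $|y|\ge2$. Set $\zeta(y)=\zeta_0(y)-\zeta_0(2y)$ and $J=\lceil\log_2n\rceil$. The function $\sum_{\nu=0}^J\zeta(2^\nu y)$ takes values in $[0,1]$ and equals $1$ when $2^{-J}\le|y|\le1$.

The pairs with $|y_{ij}|<2^{-J}$ contribute at most $2^{-J}n\le1$ to $\sum|w_{ij}||U_{ij}|^2$. Those with $|y_{ij}|>1$ contribute at most $\sum|y_{ij}|^2|U_{ij}|^2=\sum_l\|X_l\|_2^2\le1$. Therefore
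$$
\sum_{i,j}w_{ij}|U_{ij}|^2\le2+\sum_{\nu=0}^J|\Sigma(2^\nu)|,\qquad
\Sigma(s)=\sum_{i,j}w_{ij}\,\zeta(sy_{ij})|U_{ij}|^2 . \tag{5.1}
$$

*Step 2: smoothing.* For $\xi\in\mathbb R^{m+1}$, let $\beta_\xi(Y)=[e^{\mathrm i\xi\cdot z_{ij}}Y_{ij}]$. This operation multiplies $Y$ on each side by a diagonal unitary matrix. Let $P$ be the Poisson density on $\mathbb R^{m+1}$. It is proportional to $(1+|\xi|^2)^{-(m+2)/2}$ and satisfies $\int e^{\mathrm i\xi\cdot z}P(\xi)\,d\xi=e^{-|z|}$. Define
$$
Y_{l,s}=\big[e^{-s|z_{ij}|}(X_l)_{ij}\big]=\int\beta_{s\xi}(X_l)P(\xi)\,d\xi=\frac{\mathrm i}s\int\beta_{s\xi}(U)\,\partial_lP(\xi)\,d\xi ,
$$
where the last identity is an integration by parts. It follows that $\|Y_{l,s}\|_1\le\|X_l\|_1\le1$ and $\|Y_{l,s}\|\le c_4/s$ for a constant $c_4$. Moreover, $Y_{l,2s}=\int\beta_{s\xi}(Y_{l,s})P(\xi)\,d\xi$.

Set
$$
e_{l,s}(\xi)=2\|Y_{l,s}\|_1-\|Y_{l,s}+\beta_{s\xi}(Y_{l,s})\|_1\ge0 .
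$$
If $\xi$ and $\xi'$ are independent with density $P$, then $\xi-\xi'$ has density $\widetilde P(\xi)=2^{-m-1}P(\xi/2)$. Unitary invariance and convexity of the trace norm give
$$
\int e_{l,s}\widetilde P=2\|Y_{l,s}\|_1-\mathbb E\,\|\beta_{s\xi}(Y_{l,s})+\beta_{s\xi'}(Y_{l,s})\|_1\le2\big(\|Y_{l,s}\|_1-\|Y_{l,2s}\|_1\big). \tag{5.2}
$$

*Step 3: one scale.* Choose an even real function $\sigma\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-2,2]$. For $z=(y,w)$, put
$$
g(z)=w\,\sigma(w)\,\zeta(y)\,|y|^{-2}e^{2|z|} .
$$
Because $\zeta$ vanishes near $0$, the function $g$ is smooth. It is also real, odd, and compactly supported. Hence $g(z)=\int\sin(\xi\cdot z)\,\tilde g(\xi)\,d\xi$ for a real Schwartz function $\tilde g$.

Whenever $\zeta(sy_{ij})\ne0$, we have $|sw_{ij}|\le2$ and thus $\sigma(sw_{ij})=1$. Since $\sum_l|(X_l)_{ij}|^2=|y_{ij}|^2|U_{ij}|^2$, we obtain
$$
\Sigma(s)=s\sum_l\sum_{i,j}g(sz_{ij})|(Y_{l,s})_{ij}|^2
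=s\sum_l\int\operatorname{Im}\operatorname{tr}\big(Y_{l,s}^*\,\beta_{s\xi}(Y_{l,s})\big)\,\tilde g(\xi)\,d\xi .
$$
By Lemma 5.1, the imaginary part has modulus at most $2c_4s^{-1}e_{l,s}(\xi)^{1/2}$. The integral $\int\tilde g^2/\widetilde P$ is finite, because $1/\widetilde P$ grows polynomially. The Cauchy–Schwarz inequality and (5.2) now give a constant $c_5$ such that
$$
|\Sigma(s)|\le c_5\sum_l\big(\|Y_{l,s}\|_1-\|Y_{l,2s}\|_1\big)^{1/2}.
$$

*Step 4: summation.* Over $s=1,2,\dots,2^J$ and all $l$, the differences under the square root telescope to at most $\sum_l\|X_l\|_1=1$. Hence $\sum_{\nu=0}^J|\Sigma(2^\nu)|\le c_5\sqrt{m(J+1)}$. Inserting this in (5.1) proves the theorem. ∎

## 6 Conclusion

The eigenvalues of two normal matrices can be matched by means of a flow network and a path through resolutions. This determines, up to an absolute constant, how large the $k$th eigenvalue displacement must be allowed to be for a perturbation with given singular values. It also answers the dimension-free form of Mirsky's question for all Schatten norms with $p>1$ and for all $Q$-norms.

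Two questions remain open. The first is whether the factor $\sqrt{\log(2n)}$ in Theorem 5.2, and more generally the logarithm in Corollary 4.3(iii), can be replaced by a constant. The second is to find the best constants, which our proofs do not attempt to optimize.
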